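\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\Sch}{\textsc{Schrijver}}
\newcommand{\Kneser}{\textsc{Kneser}}
\newcommand{\Blocks}{\textsc{Blocks}}
\newcommand{\Lonely}{\textsc{Lonely}}
\newcommand{\Pigeon}{\textsc{Pigeon}}
\newcommand{\EOL}{\textsc{End-of-Line}}
\newcommand{\PPA}{\mathsf{PPA}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\PPADS}{\mathsf{PPADS}}
\newcommand{\PPP}{\mathsf{PPP}}
\newcommand{\PLS}{\mathsf{PLS}}
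\newcommand{\PPAp}[1]{\mathsf{PPA}\text{-}#1}

\begin{document}

\title{{\bf The Schrijver Problem with Few Colors:\\ A Search Problem Between PPAD and PPA}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Schrijver graph $S(n,k)$ has chromatic number $\chi=n-2k+2$. The total search problem $\Sch(n,k,m)$ asks for a monochromatic edge in a given coloring of $S(n,k)$ with $m<\chi$ colors. It is known to be $\PPA$-complete for $m=\chi-1$.

We study the problem when $m$ is a constant fraction of $\chi$, and we prove that in the black-box model it lies strictly between $\PPAD$ and $\PPA$. All constant fractions give equivalent problems. These problems are hard for a principle of counting modulo exponentially large powers of two, which contains $\PPAD$. In the black-box model, they belong to none of $\PPAD$, $\PPP$, $\PLS$, and $\PPAp{p}$ for odd primes $p$, and yet they are not $\PPA$-hard. We also locate the point at which $\PPA$-hardness ends. It holds when $\chi-m\le\chi^{1-\varepsilon}$ for a constant $\varepsilon>0$, and no black-box reduction establishes it when $\chi-m\ge\chi^{1-o(1)}$.

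The hardness proof is built from products of Hopf maps. The limitation on hardness uses equivariant $K$-theory and bounds on torsion in stable homotopy.
\end{abstract}

\section{Introduction}

The Kneser graph $K(n,k)$, where $n\ge 2k$, has the $k$-subsets of $[n]=\{1,\ldots,n\}$ as vertices and the pairs of disjoint sets as edges. Lov\'asz~\cite{Lovasz78} used the Borsuk--Ulam theorem to show that its chromatic number is $n-2k+2$. Schrijver~\cite{Schrijver78} showed that the chromatic number does not drop if one keeps only the {\em stable} sets, those with no two cyclically consecutive elements. The resulting graph is denoted by $S(n,k)$. Throughout the paper we write $\chi=n-2k+2$.

These theorems define total search problems: given a coloring with too few colors, find a monochromatic edge. The complexity of such a problem reflects the principle that is needed to prove its totality. The class $\PPA$ corresponds to the parity argument and to the Borsuk--Ulam theorem, $\PPAD$ to Brouwer's fixed point theorem, $\PPP$ to the pigeonhole principle, $\PLS$ to potential arguments, and $\PPAp{p}$ to counting modulo $p$ (see~\cite{Papa94,FG19,GKSZ20}). Haviv~\cite{Haviv22} proved that the problem for $S(n,k)$ with $\chi-1$ colors is $\PPA$-complete. The corresponding problem for $K(n,k)$, called $\Kneser$, was proposed by Deng, Feng, and Kulkarni~\cite{DFK17}.

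In~\cite{Haviv23}, Haviv introduced the problem $\Sch(n,k,m)$, in which the coloring of $S(n,k)$ uses $m=m(n,k)<\chi$ colors, and studied how its complexity depends on $m$. He gave a polynomial-time algorithm for $m=O(n/k)$, and he reduced the case $m=\lfloor n/2\rfloor-2k+1$ to $\Kneser$. He later placed this case in $\PPAp{3}$~\cite{Haviv24}, which is evidence that it is not $\PPA$-hard. These results do not cover, for instance, colorings with $\chi/2$ or $\chi/100$ colors. In other words, they leave open whether a weak form of Schrijver's theorem can be proved by a weaker principle.

A similar question has been studied for consensus halving of $r$ measures. That problem remains $\PPA$-complete with $r+r^{1-\varepsilon}$ cuts~\cite{FHSZ23}, and it lies in $\PPAp{3}$ with $8r$ cuts~\cite{GL23}. One might therefore expect that $\Sch(n,k,m)$ with a small constant fraction of $\chi$ colors either remains $\PPA$-complete or falls into one of the other standard classes. We show that in the black-box model it does neither.

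\subsection{Our Contribution}

For a constant $\alpha\in(0,1)$, let $\Sch_\alpha$ denote the problem $\Sch(n,k,m)$ with $m=\lceil\alpha(\chi-1)\rceil$. This problem lies in $\PPA$ by~\cite{Haviv22}. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\alpha\in(0,1)$, the following hold.
\begin{enumerate}
\item\label{it:equiv} $\Sch_\alpha$ is $\PPAD$-hard and is polynomial-time equivalent to $\Sch_\beta$ for every $\beta\in(0,1)$.
\item\label{it:notin} In the black-box model, $\Sch_\alpha$ lies in none of $\PPP$, $\PLS$, and $\PPAp{p}$ for odd primes $p$. In particular, it lies neither in $\PPAD$ nor in $\PPADS$.
\item\label{it:nothard} In the black-box model, $\Sch_\alpha$ is not $\PPA$-hard.
\end{enumerate}
\end{theorem}

Thus, the problems $\Sch_\alpha$ define a single complexity class, which in the black-box model strictly contains $\PPAD$ and is strictly contained in $\PPA$. Even the bound $\chi(S(n,k))\ge(n-2k)/100$ has no efficient black-box derivation from Brouwer's theorem or from the pigeonhole principle, although it is strictly weaker than the parity argument. Note that $\Sch_{1/2}$ has $\lfloor n/2\rfloor-k+1$ colors. So the membership in $\PPAp{3}$ that holds for $\lfloor n/2\rfloor-2k+1$ colors fails in the black-box model once $k$ colors are added.

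\subsubsection{Hardness}

A set of size $q^2+1$ cannot be partitioned into blocks of size $q\ge2$. Let $\Blocks$ be the problem of finding an error in an alleged partition of this kind, where $q=2^\ell$ and the input size is polynomial in $\ell$ (see Definition~\ref{def:blocks}).

\begin{theorem}\label{thm:blocks}
For every $\alpha\in(0,1)$, $\Blocks$ is reducible to $\Sch_\alpha$ by a polynomial-time black-box reduction.
\end{theorem}

The proof starts from the Hopf map $S^3\to S^2$. This map commutes with complex conjugation, has degree $2$ on the fixed circles, and turns two coordinates that change sign into one. A product of $\ell$ Hopf maps therefore removes $\ell$ such coordinates, at the price of degree $2^\ell$ on the fixed points. An alleged partition lets us pretend that $1$ is a multiple of $2^\ell$, so that this price can be paid. The outcome is an odd Lipschitz map that lowers the dimension by a constant factor, and each of its approximate zeros exposes an error in the partition. Item~\ref{it:notin} of Theorem~\ref{thm:main} then follows from lower bounds for $\Blocks$.

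\subsubsection{The Limit of PPA-Hardness}

Let $\Lonely_N$ be the $\PPA$-complete problem of finding an error in an alleged perfect matching on an odd number $N$ of points. We bound the number of colors that any black-box reduction from it can spare.

\begin{theorem}\label{thm:limit}
Let $N$ be a sufficiently large odd integer. If $\Lonely_N$ has a black-box reduction of depth $t$ to colorings of $S(n,k)$ with $m$ colors, where $n,t\le N^{1/100}$, then
\[ \chi-m=O\Big(1+\chi\cdot\frac{\log n}{\log N}\Big).\]
\end{theorem}

The proof hides a small set of points in a random matching, so that the reduction sees at most $K=O(1+\chi\log n/\log N)$ of them locally. From this we construct an equivariant map between spheres whose degree on the fixed points contains only $O(K)$ factors of $2$. A theorem in the spirit of Bredon~\cite{Bredon67} and Landweber~\cite{Landweber69} requires about $(\chi-m)/2$ such factors. Combined with the disjoint-copies device of~\cite{FHSZ23}, Theorem~\ref{thm:limit} yields the following threshold.

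\begin{corollary}\label{cor:threshold}
For every constant $\varepsilon\in(0,1)$, the problem $\Sch(n,k,m)$ with $m=\max(1,\chi-\lceil\chi^{1-\varepsilon}\rceil)$ is $\PPA$-complete. If $\chi-m\ge\chi^{1-o(1)}$ as $\chi\to\infty$, then $\Sch(n,k,m)$ is not $\PPA$-hard in the black-box model.
\end{corollary}

Our separations are in the black-box model, as are the known separations among the classes themselves~\cite{BCEIP98,GHJ22}. Unconditional white-box separations would imply $\mathsf{P}\neq\mathsf{NP}$. Our hard instances have $n=(2+o(1))\cdot k$. We do not settle the complexity of $\Kneser$, nor the algorithmic questions of~\cite{Haviv23} on $\lfloor n/2\rfloor-2k+1$ colors and on the Cycle plus Triangles problem.

\subsection{Outline}
Section~\ref{sec:prelim} contains definitions and tools. Section~\ref{sec:maps} translates between colorings and odd maps. Section~\ref{sec:blocks} studies $\Blocks$ and proves Theorem~\ref{thm:blocks}. Section~\ref{sec:limit} proves Theorem~\ref{thm:limit} and derives Corollary~\ref{cor:threshold} and Theorem~\ref{thm:main}.

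\section{Preliminaries}\label{sec:prelim}

Unless indicated otherwise, $\|\cdot\|$ is the maximum norm. We write $z_+=\max(z,0)$, and $v_2(D)$ denotes the exponent of $2$ in a nonzero integer $D$.

\subsection{Schrijver Graphs}

Put $d=n-2k$. The graph $S(n,k)$ has at most $n^{d+1}$ vertices (see~\cite{Haviv23}). We need a quantitative form of Gale's lemma~\cite{Gale56}. Its proof uses the familiar alternating subsequences (see, e.g.,~\cite{Ziegler02}).

\begin{lemma}\label{lem:gale}
There are a finite set $\Phi$ with an involution $\varphi\mapsto-\varphi$, vertices $A_\varphi$ of $S(n,k)$, and functions $\pi_\varphi:\R^{d+1}\setminus\{0\}\to[0,1]$ for $\varphi\in\Phi$, invariant under positive scaling, with the following properties. Here $\Sigma(x)=\{\varphi \mid \pi_\varphi(x)>0\}$.
\begin{enumerate}
\item $\sum_\varphi\pi_\varphi(x)=1$, $\ \pi_{-\varphi}(-x)=\pi_\varphi(x)$, and $|\Sigma(x)|\le d+1$.
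\item $A_\varphi\cap A_{-\psi}=\emptyset$ for all $\varphi,\psi\in\Sigma(x)$.
\item The map $x\mapsto(\pi_\varphi(x))_\varphi$ is $\poly(n)$-Lipschitz from the unit sphere to $\ell_1$. For rational $x$, the values $\pi_\varphi(x)$ and the sets $A_{\pm\varphi}$ for $\varphi\in\Sigma(x)$ are computable in polynomial time.
\item There are at most $(5n)^{4d+1}$ distinct sets $\Sigma(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi$ be the set of vectors in $\{-1,0,1\}^n$ that have an alternating subsequence of $2k$ nonzero entries. For $\varphi\in\Phi$, take the lexicographically first set of positions of such a subsequence. It is the same for $\varphi$ and $-\varphi$. Let $A_\varphi$ consist of those of its positions where $\varphi$ is positive. The signs alternate cyclically along these positions, so $A_\varphi$ is a stable $k$-set.

Scale $x$ so that $\|x\|_1=n$. Divide $[0,n]$ into consecutive intervals of lengths $|x_1|,\ldots,|x_{d+1}|$, and let $s_x$ equal $\sign(x_i)$ on the $i$th interval. This function has at most $d$ sign changes. Put $y_j=(-1)^j\int_{j-1}^j s_x$ for $j\in[n]$. For $\tau\in(0,1)$, let $\varphi^\tau_j$ be $\sign(y_j)$ if $|y_j|>\tau$, and $0$ otherwise.

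Let $U$ be the set of $j$ for which $s_x$ does not change sign in $(j-1,j)$, so that $y_j=\pm1$ on $U$. Let $j<j'$ be consecutive elements of $U$. Each of the $j'-j-1$ cells between them contains a sign change. If there are no further sign changes between them, then $y_{j'}=-y_j$. Hence, if $e$ is the number of consecutive pairs in $U$ with equal values, then $(n-|U|)+e\le d$. So $y$ has an alternating subsequence in $U$ of length $|U|-e\ge2k$, and $\varphi^\tau\in\Phi$. Define $\pi_\varphi(x)$ as the measure of $\{\tau \mid \varphi^\tau=\varphi\}$.

Item 1 holds because $|y_j|<1$ for at most $d$ indices. Item 2 holds because $y$ is positive on $A_\varphi$ and negative on $A_{-\psi}$. For Item 3, note that $y$ is a $\poly(n)$-Lipschitz function of $x$, and that replacing $y$ by $y'$ changes $\varphi^\tau$ on a set of measure at most $\|y-y'\|_1$. For Item 4, record for each $j$ the product of $(-1)^j\sign(y_j)$ with the rank of $|y_j|$ among the distinct nonzero absolute values. This sequence determines $\Sigma(x)$, takes at most $2d+3$ values, and changes its value at most $2d$ times. There are at most $n^{2d}(2d+3)^{2d+1}$ such sequences.
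\end{proof}

\subsection{Complexity Classes}

The input of each of our problems is a collection of functions. They are given by circuits in the white-box model and by oracles in the black-box model. The {\em size} of an instance is $n$ for $\Sch(n,k,m)$, and the bit length of the arguments of the functions for the other problems.

A {\em black-box reduction} of depth $t$ from $P$ to $Q$ fixes the parameters of an instance of $Q$ and computes each entry of that instance by a decision tree of depth $t$ over the entries of the instance of $P$. For each potential solution of $Q$ it has a further tree of depth $t$, the {\em output tree}, which returns a solution of $P$ whenever that solution of $Q$ is valid. The reduction is {\em efficient} if $t$ and the size of the new instance are polynomial in the size of the original one. The black-box version of a class consists of the problems with an efficient black-box reduction to its complete problem~\cite{BCEIP98,GHJ22}. All the polynomial-time reductions constructed in this paper are also efficient black-box reductions.

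We use the following complete problems~\cite{Papa94,BCEIP98}.
\begin{itemize}
\item $\Lonely_N$, for $\PPA$. Given $f:[N]\to[N]$ with $N$ odd, find $i$ with $f(i)=i$ or $f(f(i))\ne i$.
\item $\Pigeon$, for $\PPP$. Given a function from $[M]$ to $[M-1]$, find a collision.
\item $\EOL$, for $\PPAD$. Given the successor and predecessor functions of a digraph with in-degrees and out-degrees at most $1$, in which $0$ is the first vertex of a nontrivial path, find another endpoint of a nontrivial path.
\end{itemize}
We have $\PPAD\subseteq\PPADS\subseteq\PPP$. In the black-box model, $\PPAD\not\subseteq\PLS$ (\cite{Morioka01}; see~\cite{GHJ22}).

For $\PPAp{p}$ we rely on a result of Beame and Riis~\cite{BR98}. They proved that Nullstellensatz refutations over $\mathbb{F}_p$ of a bijection between $N+p^e$ and $N$ points have degree at least $2^e-1$, provided that $N\ge((p+2)^e-p^e)/2$. Membership in black-box $\PPAp{p}$ yields refutations of polynomial degree (see~\cite{BCEIP98,GKSZ20}), so we have the following.

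\begin{theorem}[\cite{BR98}]\label{thm:BR}
Let $p$ be a prime and put $N=(p+2)^e$. Given $f:[N+p^e]\to[N]$ and $g:[N]\to[N+p^e]$, consider the problem of finding a point at which $g\circ f$ or $f\circ g$ differs from the identity. In the black-box model, this problem is not in $\PPAp{p}$.
\end{theorem}

\subsection{Computational Problems}

In $\Sch(n,k,m)$, the input is a coloring $c$ of the vertices of $S(n,k)$ with colors from $[m]$, and a solution is a pair of disjoint vertices with equal colors. The other problem that we study is the following.

\begin{definition}\label{def:blocks}
Let $\ell\ge1$ and $q=2^\ell$. Put $V=\{0,1\}^{2\ell}\cup\{*\}$ and $W=\{0,1\}^{\ell+1}\times\{0,1\}^\ell$. The elements of $\{0,1\}^{\ell+1}$ are called {\em names}. The input of $\Blocks$ consists of a set $B$ of names, given by its indicator function, and of functions $f:V\to W$ and $g:W\to V$. Let $W_B=B\times\{0,1\}^\ell$. A solution is a point $v\in V$ with $f(v)\notin W_B$ or $g(f(v))\ne v$, or a point $y\in W_B$ with $f(g(y))\ne y$.
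\end{definition}
\noindent
The problem is total, because $q$ divides $|W_B|$ and does not divide $|V|=q^2+1$.

\subsection{Topological Tools}

The two results below are needed only in Section~\ref{sec:limit}.

\begin{theorem}[{Mathew~\cite[Theorem~1.3]{Mathew16}}]\label{thm:mathew}
Let $X$ be a connective spectrum and let $K\ge1$. The cokernel of the Hurewicz map $\pi_K(X)\to H_K(X;\Z)$ is annihilated by a positive integer $E$ with $v_2(E)\le\lceil(K-1)/2\rceil+3$.
\end{theorem}

Let $S^{a\sigma+r}$ denote the one-point compactification of $\R^a\times\R^r$, on which $\Z_2$ acts by negating the first factor. Its fixed set is $S^r$. The next lemma is a weak form of the theorem of Landweber~\cite{Landweber69}, and we recall its standard proof.

\begin{lemma}\label{lem:landweber}
If a based $\Z_2$-map $S^{a\sigma+r}\to S^{b\sigma+r}$ has degree $D\ne0$ on the fixed spheres, then $v_2(D)\ge\lfloor a/2\rfloor-\lceil b/2\rceil$.
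\end{lemma}

\begin{proof}
Put $a'=\lfloor a/2\rfloor$ and $b'=\lceil b/2\rceil$, and let $L$ be the complex sign representation. After restricting the source, enlarging the target, and suspending, the two spheres are the compactifications of $L^{a'}\oplus\mathbb{C}^{r'}$ and $L^{b'}\oplus\mathbb{C}^{r'}$. By the Thom isomorphism in equivariant $K$-theory~\cite{Segal68}, the map pulls the Thom class back to $z$ times the Thom class, for some $z$ in the representation ring of $\Z_2$. Restricting to the fixed spheres gives $z\cdot(1-L)^{a'}=D\cdot(1-L)^{b'}$. Evaluating characters at the generator gives $z(-1)\cdot2^{a'}=D\cdot2^{b'}$, where $z(-1)$ is an integer.
\end{proof}

\section{Colorings and Odd Maps}\label{sec:maps}

Our reductions pass through the following notion.

\begin{definition}
A search problem {\em admits $(a,b)$-compressors} if to each instance we can attach an odd $L$-Lipschitz map $G:\R^a\to\R^b$ as follows. The integers $a>b\ge1$ and $L$ are polynomially bounded and efficiently computable from the parameters of the instance. Given access to the instance and a rational point $x$, one can compute $G(x)$ exactly in polynomial time. If $\|G(x)\|<\|x\|/L$, one can also compute a solution of the instance in polynomial time.
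\end{definition}

The direct sum of polynomially many copies of a compressor is a compressor, and so is the direct sum of a compressor with an identity map. To see this, look at the summand on which $\|x\|$ is attained. The composition of two compressors for the same instance is a compressor with constant $L^2$.

\begin{lemma}\label{lem:tomap}
For $2\le m<\chi$, the problem $\Sch(n,k,m)$ admits $(\chi-1,m-1)$-compressors.
\end{lemma}

\begin{proof}
Let $c$ be the coloring, and let $e_1,\ldots,e_m$ be the standard basis of $\R^m$. With the notation of Lemma~\ref{lem:gale}, define $G_0(0)=0$ and
\[ G_0(x)=\|x\|\cdot\sum_\varphi\pi_\varphi(x)\cdot\big(e_{c(A_\varphi)}-e_{c(A_{-\varphi})}\big).\]
This map is odd and $\poly(n)$-Lipschitz on $\R^{d+1}=\R^{\chi-1}$. Let $G$ be obtained from $G_0$ by dropping the last coordinate. If none of the edges $\{A_\varphi,A_{-\psi}\}$ with $\varphi,\psi\in\Sigma(x)$ is monochromatic, then there is no cancellation in the sum. In this case, the positive and negative parts of $G_0(x)$ both have $\ell_1$-norm $\|x\|$, so $\|G(x)\|\ge\|x\|/m$.
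\end{proof}

For the converse, we read a stable set through its alternating sums over arcs, much as in the wide colorings of Simonyi and Tardos~\cite{ST06}.

\begin{lemma}\label{lem:tocolor}
If a problem admits $(a,b)$-compressors, then from each instance one can efficiently construct a coloring with $b+1$ colors of a graph $S(n,k)$ with $\chi\in\{a,a+1\}$, such that every monochromatic edge efficiently yields a solution.
\end{lemma}

\begin{proof}
Let $d$ be the even number in $\{a-2,a-1\}$. Put $w=2ab^2L^2$, $n=aw$, and $k=(n-d)/2$. Split $[n]$ into arcs $I_1,\ldots,I_a$ of length $w$. For a stable $k$-set $A$, define $y_A\in[-1,1]^a$ by
\[ (y_A)_i=\frac2w\sum_{j\in A\cap I_i}(-1)^j.\]
Exactly $d<a$ edges of the $n$-cycle avoid $A$, so some arc contains no such edge. On that arc, $A$ consists of all the even elements or of all the odd ones. Thus $\|y_A\|=1$. If $A$ and $A'$ are disjoint vertices, then $A\cup A'$ misses just $d$ elements, so $\|y_A+y_{A'}\|\le2d/w$.

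Append a coordinate to $G(y_A)$ to obtain a vector $z_A\in\R^{b+1}$ with sum zero. Color $A$ by the index of a largest coordinate of $z_A$. That coordinate is at least $\|G(y_A)\|/b$. If disjoint vertices $A,A'$ both have color $i$, then, as $G$ is odd and $L$-Lipschitz,
\[ \|G(y_A)\|/b\le(z_A+z_{A'})_i\le b\cdot\|G(y_A)-G(-y_{A'})\|\le 2bLd/w.\]
Hence $\|G(y_A)\|<1/L$, and $y_A$ yields a solution.
\end{proof}

\begin{proposition}\label{prop:amplify}
If a problem admits $(a,b)$-compressors with $b\le\gamma a$ for a constant $\gamma<1$, then it is reducible to $\Sch_\alpha$ for every $\alpha\in(0,1)$. In particular, all the problems $\Sch_\alpha$ are equivalent.
\end{proposition}

\begin{proof}
Adding identity coordinates gives a compressor from $\R^{b+i(a-b)}$ to $\R^{b+(i-1)(a-b)}$ for each $i\ge1$. Compose these for $i\le j=\lceil1/(\alpha(1-\gamma))\rceil$. Since $j$ is a constant, we obtain $(a',b)$-compressors with $a'=b+j(a-b)\ge1+a/\alpha$. Lemma~\ref{lem:tocolor} then produces a coloring with $b+1\le a\le\alpha(\chi-1)$ colors.

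By Lemma~\ref{lem:tomap}, $\Sch_\beta$ admits compressors with $b\le\beta a$, apart from the trivial instances with one color. This gives the last assertion.
\end{proof}

\section{Counting Modulo Large Powers of Two}\label{sec:blocks}

\subsection{Lower Bounds for Blocks}

\begin{proposition}\label{prop:blockshard}
The problem $\Blocks$ is $\PPAD$-hard. In the black-box model, it lies in none of $\PLS$, $\PPAp{p}$ for odd primes $p$, and $\PPP$.
\end{proposition}

\begin{proof}
Take an instance of $\EOL$ on $\{0,1\}^{2\ell}$. Let $B$ be a fixed set of $q$ names, and identify $W_B$ with the vertex set. Put $f(*)=0$ and $g(0)=*$. For every arc $(u,v)$, put $f(u)=v$ and $g(v)=u$. Let $f$ and $g$ be the identity on the vertices on which they are not yet defined. Every solution of $\Blocks$ is then an endpoint of a nontrivial path other than $0$. This proves the $\PPAD$-hardness, which implies the claim on $\PLS$.

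Next, take an instance of the problem of Theorem~\ref{thm:BR} with $p$ odd, and let $q$ be the smallest power of $2$ with $q\ge N+p^e$. Choose $0<h<q$ with $hp^e\equiv1\pmod q$. Form the disjoint union of $h$ copies of the instance, and add identically matched pairs until the larger side has $q^2+1$ points. The smaller side then has $q^2+1-hp^e$ points. This is a multiple of $q$, so we can identify that side with $W_B$ for a fixed set $B$. Every solution of $\Blocks$ is a solution of one of the copies, so $\Blocks$ is not in black-box $\PPAp{p}$.

For $\PPP$, we combine an argument of Beame et al.~\cite{BCEIP98} with weights similar to those used for the knapsack problem~\cite{Grigoriev01}. A {\em state} $\rho$ consists of disjoint sets $B^1,B^0$ of names, declared to be inside and outside $B$, and of a partial matching $\mu$ between $V$ and $B^1\times\{0,1\}^\ell$. Its {\em items} are these declarations and the pairs of $\mu$, and $|\rho|$ is the number of items. Two states are {\em compatible} if their union is a state. With $x=(q^2+1)/q$, and with $(z)_i$ denoting the falling factorial, define
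\[ w(\rho)=\frac{(x)_{|B^1|}\cdot(2q-x)_{|B^0|}}{(2q)_{|B^1|+|B^0|}\cdot(q^2+1)_{|\mu|}}.\]
This weight is positive whenever $|\rho|<q$.

A query extends a state as follows, unless the state already answers it. A query on a name declares it to be inside or outside $B$. A query $g(y)$ first declares the name of $y$. If that name is outside $B$ the answer is $*$, and otherwise $y$ is matched to an unmatched point of $V$. A query $f(v)$ matches $v$ to an unmatched point whose name is not in $B^0$, and puts that name in $B^1$. Each query adds at most two items.

The weights of the possible extensions sum to $w(\rho)$. This is immediate for the first two kinds of queries. For $f(v)$, the sum is
\[ w(\rho)\cdot\frac{(q|B^1|-|\mu|)+q(x-|B^1|)}{q^2+1-|\mu|}=w(\rho).\]

\smallskip\noindent{\em Claim.} Suppose that $|\rho|+5s^2<q$, and let $\calF$ be a family of pairwise incompatible states, each extending $\rho$ by at most $s$ items. Then $\sum_{\tau\in\calF}w(\tau)\le w(\rho)$.

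\smallskip
We use induction on $s$. The claim is clear if $\calF$ is empty or contains $\rho$, which covers $s=0$. Otherwise, fix $\sigma\in\calF$. Starting from $\rho$, query every name declared in $\sigma\setminus\rho$, and query both $f(v)$ and $g(y)$ for every pair $(v,y)$ of $\sigma\setminus\rho$. The resulting states $\rho'$ have at most $|\rho|+4s$ items, and their total weight is $w(\rho)$. Making the same queries from $\tau\in\calF$ shows that $w(\tau)=\sum w(\tau\cup\rho')$, where the sum is over the states $\rho'$ compatible with $\tau$.

Each such $\rho'$ shares with $\tau$ an item outside $\rho$. This is clear for $\tau=\sigma$. For $\tau\ne\sigma$, the states $\tau$ and $\sigma$ disagree on a name, or on the partner of a point, and $\rho'$ decides that name or that partner as $\tau$ does. Hence, for a fixed $\rho'$, the states $\tau\cup\rho'$ are pairwise incompatible and extend $\rho'$ by at most $s-1$ items. By induction, their total weight is at most $w(\rho')$. Summing over $\rho'$ proves the claim.

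\smallskip
Now suppose that $\Blocks$ has a reduction of depth $t$ to $\Pigeon$, where $20(t+1)^2<q$. Run the tree of each of the $M$ pigeons from the empty state. For each pigeon, this gives pairwise incompatible final states of total weight $1$, each with at most $2t$ items and each labeled by a hole.

Final states of two different pigeons with the same hole are also incompatible. Otherwise, we could extend their union by running the output tree for this collision and querying its output. On any input consistent with the resulting state, the collision occurs and the output is not a solution. So by the claim, each hole receives total weight at most $1$. This gives $M\le M-1$, a contradiction. Thus $t=\Omega(2^{\ell/2})$.
\end{proof}

\subsection{The Reduction}

We need two lemmas. The first supplies, for each point $w$ of a sphere, a well-conditioned frame that changes sign with $w$.

\begin{lemma}\label{lem:frame}
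Given $s$, one can construct in polynomial time a rational bilinear map $\Lambda:\R^s\times\R^s\to\R^M$ with $M=O(s)$, such that for all $w$ and $z$,
\[ \|w\|\cdot\|z\|/\poly(s)\le\|\Lambda(w,z)\|\le\poly(s)\cdot\|w\|\cdot\|z\|.\]
\end{lemma}

\begin{proof}
By~\cite{CRVW02}, there are a constant $\delta>0$ and an explicit bipartite graph of constant left degree with the following properties. It has $N=O(s)$ left vertices, where $N\ge2s$, and at most $N/2$ right vertices. Every set of at most $2\delta N$ left vertices has at least $7/8$ times as many neighbors as it has incident edges.

By~\cite[Theorem~3]{BGIKS08}, every vector $y$ in the kernel of its biadjacency matrix satisfies $\|y\|_1\le6\|y-y'\|_1$, where $y'$ keeps the $\lfloor\delta N\rfloor$ entries of $y$ that are largest in absolute value. Thus more than $\delta N$ entries of $y$ have absolute value at least $\|y\|_1/(6N)$. The kernel has dimension at least $s$. By Gram--Schmidt orthogonalization and scaling, we find a rational linear map $E$ from $\R^s$ to the kernel with $\|z\|_2\le\|Ez\|_2\le2\|z\|_2$.

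Finally, take an explicit constant-degree expander on $[N]$ that has an edge between every two sets of size at least $\delta N$ (see~\cite{HLW06}). Let $\Lambda(w,z)$ list the products $(Ew)_i\cdot(Ez)_j$ over the ordered edges $(i,j)$.
\end{proof}

The second lemma is the core of the reduction. It deforms the identity into a map with no zeros, with the help of a reference vector $w$.

\begin{lemma}\label{lem:deform}
There is a constant $c>0$ for which the following holds. Let $s=4\ell+3$. For every instance of $\Blocks$, there is a map
\[ \Psi=(\Psi',\Psi''):\R^s\times\{w\in\R^{2\ell} \mid \|w\|=1\}\times[0,8]\to\R^s\times\R^\ell\]
with these properties.
\begin{enumerate}
\item\label{d:sym} $\Psi'(z,w,\tau)$ is even in $w$, and $\Psi''(z,w,\tau)$ is odd in $w$.
\item\label{d:ends} $\Psi(z,w,\tau)=(z,0)$ for $\tau\le1$, and $\|\Psi(z,w,8)\|\ge1$.
\item\label{d:sol} From a rational point with $\|\Psi(z,w,\tau)\|<c\|z\|$, a solution can be computed in polynomial time.
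\item\label{d:lip} $\Psi$ is computable in polynomial time, and it is $\poly(\ell,R)$-Lipschitz on $\|z\|\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf The Hopf map.} For $\zeta\in\R$ and $\omega\in\R^2$, define $\eta(\zeta,\omega)=(\eta_1,\eta_2)\in\R^2$ by
\[ \eta_1+\mathrm{i}\eta_2=\big(|\zeta|+|\omega_1|-4+\mathrm{i}\omega_2\big)\cdot\frac{\zeta+\mathrm{i}\omega_1}{|\zeta|+|\omega_1|},\]
and put $\eta=(2,0)$ if $\zeta=\omega_1=0$. The fraction has modulus at least $1/\sqrt2$. Hence $\|\eta\|\le1$ implies $2\le|\zeta|+|\omega_1|\le6$ and $|\omega_2|\le2$, and $\eta$ is Lipschitz on a neighborhood of that region. We use three facts:
\begin{itemize}
\item $\eta_1$ is even in $\omega$, and $\eta_2$ is odd in $\omega$.
\item $\eta(\zeta,0)=(\zeta-4\,\sign(\zeta),0)$ for $\zeta\ne0$.
\item $\|\eta\|\ge1$ whenever $\|\omega\|\ge6$ or $|\zeta|\ge6$.
\end{itemize}

{\bf Pieces.} For $y\in\R^{s-1}\times\R^\ell$, put $\nu=\min(1,\|y\|)$ and
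\[ \iota(y)=\big(2\nu-1,\ (1-\nu)y\big)\in\R^s\times\R^\ell.\]
This map is $O(1)$-Lipschitz and has norm at least $1/5$. It equals $e_0=(1,0,\ldots,0)$ when $\|y\|\ge1$.

We describe maps by lists of {\em pieces}, which are functions into $\R^{s-1}\times\R^\ell$. A piece $P$ is {\em active} at the points where $\|P\|<1$, and at most one piece will be active at each point. The described map equals $\iota(P)$ where $P$ is active, and equals $e_0$ where no piece is active. If every $\iota\circ P$ is $O(1)$-Lipschitz, then so is the described map, because comparing two points involves at most two pieces.

Identify bits with $\pm4$, and identify $*$ with $0\in\R^{2\ell}$. Then $V\subset\R^{2\ell}$ and $W\subset\R^{\ell+1}\times\R^\ell$, and distinct points of either set are at distance at least $4$. Let $V^+=V$, and let $(B^+,f^+,g^+)$ be the given instance. Let $V^-=V\setminus\{*\}$, let $B^-$ be a fixed set of $q$ names, and let $f^-$ be a fixed efficiently computable bijection from $V^-$ to $W_{B^-}$, with inverse $g^-$.

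Write $u=(\xi,X,Y,Z)\in\R\times\R^{2\ell}\times\R^{\ell+1}\times\R^\ell=\R^{s-1}$, and put $\xi^+=\xi$ and $\xi^-=-\xi-4$. Write $w=(w_1,\ldots,w_\ell)$ with $w_i\in\R^2$. We define four stages, each a map of $(u,w,\tau)$ with $\tau\in[0,1]$. Below, $\epsilon$ ranges over $\{+,-\}$.

\smallskip
{\em Stage 1 (creating pairs).} The pieces are $(u,0)$ and, for each $v\in V^-$,
\[ \big(|\xi+2|+1-3\tau,\ X-v,\ Y,\ Z,\ 0\big).\]

{\em Stage 2 (moving to the images).} For each $v\in V^\epsilon$ there is a piece
\[ \big(\xi^\epsilon,\ X-v,\ (Y,Z)-\tau f^\epsilon(v),\ 0\big).\]

{\em Stage 3 (erasing the preimages).} For each $y\in W_{B^\epsilon}$ there is a piece
\[ \big(\xi^\epsilon,\ X-(1-\tau)g^\epsilon(y),\ (Y,Z)-y,\ 0\big).\]

{\em Stage 4 (cancelling the blocks).} For each name $\beta\in B^\epsilon$ there is a piece
\[ \big(\xi^\epsilon,\ X,\ Y-\beta,\ (\eta_1(Z_i,6\tau w_i))_{i\in[\ell]},\ (\eta_2(Z_i,6\tau w_i))_{i\in[\ell]}\big).\]

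\smallskip
In each stage, the only piece that can be active at a point is found by rounding. We round $X$ in Stage~1, $(\xi,X)$ in Stage~2, $(\xi,Y,Z)$ in Stage~3, and $(\xi,Y)$ in Stage~4. So each stage is well defined, efficiently computable, and $O(1)$-Lipschitz. No piece is active when $\|u\|\ge6$.

Stage~1 starts at $\iota(u,0)$. It ends where Stage~2 starts, since $|\xi+2|-2$ equals $\xi^+$ for $\xi\ge-2$ and equals $\xi^-$ for $\xi\le-2$. Stage~3 ends where Stage~4 starts, by the formula for $\eta(\zeta,0)$. Stage~4 ends at the constant $e_0$, since $\|w_i\|=1$ for some $i$.

The end of Stage~2 and the start of Stage~3 both have pieces of the form $(\xi^\epsilon,X-v,(Y,Z)-y,0)$. In the former the pairs $(v,y)$ are those of the form $(v,f^\epsilon(v))$ with $v\in V^\epsilon$, and in the latter they are those of the form $(g^\epsilon(y),y)$ with $y\in W_{B^\epsilon}$. If the two maps differ at $u$, then some piece is active at $u$ and belongs to only one of the two lists. This piece has $\epsilon=+$, and its $v$ or its $y$ is a solution of $\Blocks$. We insert between Stages~2 and~3 a further stage that interpolates linearly between these two maps.

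Concatenating the five stages gives a Lipschitz map $H(u,w,\tau)$ for $\tau\in[0,5]$. It runs from $\iota(u,0)$ to $e_0$, and it equals $e_0$ for $\|u\|\ge6$. Its first $s$ coordinates are even in $w$, and its last $\ell$ coordinates are odd in $w$. Every point with $\|H\|<1/5$ yields a solution.

\smallskip
{\bf Passing to a homogeneous map.} For $z=(z_0,u)\in\R^s$ with $\|z\|=1$, define $\widetilde H(z,w,\tau)=H(u/|z_0|,w,\tau)$ if $z_0<0$, and $\widetilde H=e_0$ otherwise. This map equals $e_0$ whenever $z_0\ge-1/6$, so it is Lipschitz. Extend it to all $z$ by positive homogeneity of degree $1$. Define
\[ \Psi(z,w,\tau)=\begin{cases}
(z,0) & 0\le\tau\le1,\\
(2-\tau)\cdot(z,0)+(\tau-1)\cdot\widetilde H(z,w,0) & 1\le\tau\le2,\\
\widetilde H(z,w,\tau-2) & 2\le\tau\le7,\\
(\|z\|+\tau-7)\cdot e_0 & 7\le\tau\le8.
\end{cases}\]
Items~\ref{d:sym},~\ref{d:ends}, and~\ref{d:lip} hold by construction, and so does Item~\ref{d:sol} for $\tau\notin[1,2]$.

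Let $\tau\in[1,2]$ and $\|z\|=1$. If $u=0$, then $\Psi=(z,0)\ne0$. If $u\ne0$ and $\tau<2$, then $\Psi$ has a positive multiple of $u$ among its coordinates. If $\tau=2$, then $\|\Psi\|\ge1/5$. Moreover, $\|\Psi\|$ is a continuous function of $(z_0,\|u\|,\tau)$ alone. These triples range over a compact set that does not depend on $\ell$, so $\|\Psi\|$ is bounded below by an absolute constant. This completes Item~\ref{d:sol}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Let $s=4\ell+3$, and take $\Lambda$ and $M=O(\ell)$ from Lemma~\ref{lem:frame}. We construct an $(M+2\ell,M+\ell)$-compressor for $\Blocks$. The theorem then follows from Proposition~\ref{prop:amplify}.

For $w\in\R^{2\ell}$ with $\|w\|=1$, padded with zeros, let $A_w$ be the $M\times s$ matrix of $\Lambda(w,\cdot)$, and let $A_w^+=(A_w^TA_w)^{-1}A_w^T$. The singular values of $A_w$ lie between $1/\poly(\ell)$ and $\poly(\ell)$. So both matrices have polynomial norm and are odd $\poly(\ell)$-Lipschitz functions of $w$.

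Consider $(h,x)\in\R^M\times\R^{2\ell}$ with $\|(h,x)\|=1$. Put $G(h,0)=(h,0)$. For $x\ne0$, put $w=x/\|x\|$ and $z=A_w^+h$, and define
\[ G(h,x)=\big(h-A_wz+A_w\Psi',\ \Psi''\big),\qquad\text{where }(\Psi',\Psi'')=\Psi(z,w,8\|x\|).\]
We have $G(h,x)=(h,0)$ for $\|x\|\le1/8$, so $G$ is $\poly(\ell)$-Lipschitz. Negating $(h,x)$ preserves $z$ and $\Psi'$ and negates $A_w$ and $\Psi''$, so $G$ is odd.

It remains to bound $\|G\|$ from below for $x\neq0$. The vector $h-A_wz$ is orthogonal to the range of $A_w$, hence
\[ \|G(h,x)\|\ge\big(\|h-A_wz\|+\|\Psi(z,w,8\|x\|)\|\big)/\poly(\ell).\]
If $\|x\|=1$, then $\|\Psi\|\ge1$. If $\|h\|=1$, then $\|h-A_wz\|+\|z\|\ge1/\poly(\ell)$, and $\|\Psi\|\ge c\|z\|$ unless we obtain a solution. In both cases, either $\|G(h,x)\|\ge1/\poly(\ell)$ or we obtain a solution. The positively homogeneous extension of $G$ is the required compressor.
\end{proof}

\section{The Limit of PPA-Hardness}\label{sec:limit}

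Fix a reduction as in Theorem~\ref{thm:limit}. It has a {\em color tree} for each vertex of $S(n,k)$ and an output tree for each edge. At the cost of one more query, we assume that every output tree queries the point that it returns. Let $K$ be the smallest even integer with $N^{K/4}>(5n)^{4d+1}$, where $d=n-2k$. Then
\[ 2\le K=O\Big(1+\chi\cdot\frac{\log n}{\log N}\Big)\qquad\text{and}\qquad K=O(n).\]
We will show that $\chi-m\le6K+9$.

\subsection{Hiding a Small Set}

For a set $\Sigma=\Sigma(x)$ from Lemma~\ref{lem:gale}, let $\calT_\Sigma$ consist of the color trees of $A_\varphi$ and $A_{-\varphi}$ and the output trees of $\{A_\varphi,A_{-\psi}\}$, for all $\varphi,\psi\in\Sigma$. Together, these trees make at most $t'=O(n^2(t+1))$ queries on any input.

Suppose that we are given a set $J\subseteq[N]$ of odd size and a perfect matching on $[N]\setminus J$. For a partial matching $\mu$ on $J$, let $f_\mu$ be the involution that swaps the pairs of both matchings. The solutions of $f_\mu$ are exactly the points of $J$ that $\mu$ leaves uncovered.

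\begin{lemma}\label{lem:hide}
There are a set $J$ of size $j=2K+1$ and a perfect matching on $[N]\setminus J$ such that, for every $\Sigma$ and every partial matching $\mu$ on $J$, the trees of $\calT_\Sigma$ together query at most $K$ points of $J$ on the input $f_\mu$.
\end{lemma}

\begin{proof}
Start from any choice, and relabel $[N]$ by a uniformly random permutation. Fix $\Sigma$, and fix one of the at most $j^j$ matchings $\mu$ before the relabeling. Call a query {\em fresh} if its point has been neither queried nor returned as an answer before. Conditioned on the past, a fresh query falls in $J$ with probability at most $j/(N-2t')\le2j/N$. To query more than $K$ points of $J$, at least $K/2$ fresh queries must fall in $J$. By the union bound, the failure probability is at most
\[ (5n)^{4d+1}\cdot j^j\cdot(2t'j/N)^{K/2}<N^{K/4}\cdot(2t'j^7/N)^{K/2}\le1.\]
Here we used $j\le3K$, and the fact that $2t'j^7=O(n^9(t+1))$ is at most $\sqrt N$ for large $N$.
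\end{proof}

\subsection{Choosing Partial Matchings Continuously}

Fix such a set $J$. It has no perfect matching, but every $K$ of its points can be covered by a matching. The next lemma makes such choices continuously, in a multivalued sense, with a multiplicity that contains few factors of $2$. Put
\[ \Delta=\{y\in[0,1]^J \mid y\text{ has at most $K$ nonzero entries}\},\]
and regard $S^r$ as $\R^r\cup\{\infty\}$.

\begin{lemma}\label{lem:section}
There are an integer $r\ge1$, a continuous map $v:\Delta\times S^r\to S^r$ with $v(y,\infty)=\infty$, and a partial matching $\mu(y,u)$ on $J$ for each $(y,u)$ with $v(y,u)\ne\infty$, such that the following hold.
\begin{enumerate}
\item The map $v(0,\cdot)$ has degree $D\ne0$, where $v_2(D)\le3K+3$.
\item For every $i\in J$, on the set $\{(y,u) \mid y_i=1,\ v(y,u)\ne\infty\}$, the matching $\mu(y,u)$ covers $i$, and the partner of $i$ is locally constant.
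\end{enumerate}
\end{lemma}

\begin{proof}
Consider the poset of sets $T\subseteq J$ with $|T|\le K$. By identifying sets with their indicator vectors, we identify its order complex, which has dimension $K$, with $\Delta$. The subcomplex spanned by the supersets of $T$ is $\Delta_T=\{y\in\Delta \mid y_i=1\text{ for all }i\in T\}$.

Let $M(T)$ be the set of matchings on $J$ that cover $T$ and in which every pair meets $T$. For $T\subseteq T'$, deleting the pairs that miss $T$ defines a restriction map $M(T')\to M(T)$. Give a matching $\mu$ with $|\mu|$ pairs the weight
\[ w(\mu)=2^{K-|\mu|}\cdot(K-|\mu|)!.\]
Let $|T|<K$, $i\notin T$, and $\mu\in M(T)$. If $\mu$ covers $i$, then its only preimage in $M(T\cup\{i\})$ is $\mu$ itself. Otherwise it has $j-1-2|\mu|=2(K-|\mu|)$ preimages, each with one more pair. In both cases the weights of the preimages sum to $w(\mu)$. So $w$ defines an element of the inverse limit $\lim_T\Z[M(T)]$.

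Let $\Gamma$ be the homotopy limit of the diagram of spectra $T\mapsto\Sigma^\infty M(T)_+$. Since $\Delta$ is a finite complex of dimension $K$, the spectrum $\Gamma$ is finite, with cells in dimensions $-K,\ldots,0$. Finite homotopy limits commute with smashing with $H\Z$, so $H_0(\Gamma;\Z)=\lim_T\Z[M(T)]$. Apply Theorem~\ref{thm:mathew} to the $K$-fold suspension of $\Gamma$. It gives a positive integer $E$ with $v_2(E)\le K/2+3$, such that $E\cdot w$ is the Hurewicz image of an element of $\pi_0(\Gamma)$.

We now use the Bousfield--Kan formula for the homotopy limit~\cite{BK72}, and the fact that finite homotopy limits commute with stabilization. For some $r$, our element is represented by continuous maps
\[ v_T:\Delta_T\times S^r\to M(T)_+\wedge S^r,\]
based in the second variable, such that for $T\subseteq T'$, the map $v_{T'}$ followed by the restriction agrees with $v_T$ on $\Delta_{T'}$.

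The set $M(\emptyset)$ has one element, so $v=v_\emptyset$ takes values in $S^r$. The degree of $v(0,\cdot)$ is the component of $E\cdot w$ at $T=\emptyset$, namely $D=E\cdot2^K\cdot K!$. It satisfies $v_2(D)\le3K+3$. For $(y,u)$ with $v(y,u)\ne\infty$, let $T=\{i \mid y_i=1\}$, and let $\mu(y,u)$ be the $M(T)$-component of $v_T(y,u)$. The second item follows from the continuity of the maps $v_{\{i\}}$.
\end{proof}

\subsection{The Equivariant Map}

The points that the reduction queries depend on the matching, and the matching of Lemma~\ref{lem:section} depends on the points that we ask it to cover. We resolve this circularity by a fixed point equation, as in Dold's fixed point transfer~\cite{Dold76}.

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
For $y\in\R^J$, let $\theta(y)$ be the positive part of its $(K+1)$st largest entry, and put $\kappa(y)_i=\min(2,(y_i-\theta(y))_+)$. The map $\kappa$ is continuous, and $\kappa(y)$ has at most $K$ nonzero entries. If $y\in[0,2]^J$ has at most $K$ nonzero entries, then $\kappa(y)=y$. Let $\bar y\in\Delta$ be the entrywise minimum of $\kappa(y)$ and $1$.

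We work on the set of triples $(x,y,u)\in\R^{d+1}\times\R^J\times\R^r$ with $\|x\|\le1$ and $v(\bar y,u)\ne\infty$, and we write $\mu=\mu(\bar y,u)$. Define the {\em reliability} of a point $i$ by
\[ \rho_i=(\kappa(y)_i-1)_+\quad\text{for }i\in J,\qquad\qquad\rho_i=1\quad\text{for }i\notin J.\]
By Lemma~\ref{lem:section}, wherever $\rho_i>0$, the value $f_\mu(i)$ is locally constant and differs from $i$.

Run each tree on the input $f_\mu$. The {\em reach} of a node is $0$ if the node is not visited. Otherwise, it is the minimum reliability of the points queried before it, or $1$ if there are none. The reach is a continuous function of $(y,u)$. This follows by induction on the depth of the node, because an answer can change only where the reliability of the queried point is $0$. For a vertex $A$, let $\mathrm{val}(A)\in\R^m$ be the sum, over the leaves of its color tree, of the reach of the leaf times the basis vector of its color.

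Put $s_\varphi=\|x\|\cdot\pi_\varphi(x)$, with $s_\varphi=0$ at $x=0$. Let $\delta=1/(2d+2)$ and $\omega_\varphi=\min(1,s_\varphi/\delta)$. For $\varphi,\psi\in\Sigma(x)$, list the color trees of $A_\varphi$ and $A_{-\varphi}$ with {\em priority} $\omega_\varphi$, and list the output tree of $\{A_\varphi,A_{-\psi}\}$ with priority $\min(\omega_\varphi,\omega_\psi)$. At $x=0$ the list is empty. For $i\in J$, define the {\em demand} $\lambda_i$ as the maximum of
\[ \min(\text{priority of the tree},\ \text{reach of the node})\]
over all listed trees and all their nodes that query $i$. If there is no such node, put $\lambda_i=0$. The vector $\lambda\in[0,1]^J$ is continuous and is even in $x$. By Lemma~\ref{lem:hide}, it has at most $K$ nonzero entries.

Now define
\[ F=\sum_\varphi(s_\varphi-\delta)_+\cdot\big(\mathrm{val}(A_\varphi)-\mathrm{val}(A_{-\varphi})\big)
\qquad\text{and}\qquad
\Theta(x,y,u)=\big(F,\ y-2\lambda,\ v(\bar y,u)\big).\]
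The map $\Theta$ is continuous, with values in $\R^m\times\R^J\times\R^r$. Its first component is odd in $x$, and the other two are even in $x$.

We claim that $\Theta$ has no zero with $\|x\|=1$. At such a zero we have $y=2\lambda$, hence $\kappa(y)=y$, and so $\rho_i=1$ whenever $\lambda_i=1$. By induction along its run, every tree of priority $1$ queries only points of reliability $1$.

Consider $\varphi,\psi$ with $s_\varphi,s_\psi>\delta$. The color trees of $A_\varphi$ and $A_{-\psi}$ have priority $1$, so $\mathrm{val}(A_\varphi)$ and $\mathrm{val}(A_{-\psi})$ are the basis vectors of the colors of these vertices on the input $f_\mu$. If the two colors were equal, then the output tree of this edge would return and query a point $i$ with $f_\mu(i)=i$. This is impossible, because that tree also has priority $1$, which forces $\rho_i=1$. Thus there is no cancellation in $F$. Some $s_\varphi$ is at least $1/(d+1)>\delta$, so $F\ne0$. This proves the claim.

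All the zeros of $\Theta$ have $y\in[0,2]^J$ and $v(\bar y,u)=0$. Together with the claim, this shows that they form a compact subset of the invariant open set on which $\|x\|<1$ and $v(\bar y,u)\ne\infty$. Collapsing the complement of a small invariant neighborhood of the zeros (the Pontryagin--Thom construction) turns $\Theta$ into a based $\Z_2$-map
\[ S^{(d+1)\sigma+j+r}\to S^{m\sigma+j+r}.\]
Its degree on the fixed spheres is the degree of the restriction of $\Theta$ to $x=0$. There we have $\lambda=0$, so this restriction is $(y,u)\mapsto(y,v(\bar y,u))$. Scaling $\bar y$ to $0$ shows that its degree is $D$. By Lemmas~\ref{lem:landweber} and~\ref{lem:section},
\[ \frac{d-m-1}{2}\le\Big\lfloor\frac{d+1}2\Big\rfloor-\Big\lceil\frac m2\Big\rceil\le v_2(D)\le3K+3.\]
Therefore $\chi-m=d+2-m\le6K+9$, as required.
\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
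Membership in $\PPA$ and the $\PPA$-hardness for $\chi-1$ colors are proved in~\cite{Haviv22}. Take an instance with $\chi-1$ colors and $d=n-2k\ge1$, the case $d=0$ being trivial. By Lemma~\ref{lem:tomap}, it has a $(d+1,d)$-compressor. Take the direct sum of $r=\lceil(2d+4)^{1/\varepsilon}\rceil$ copies, and apply Lemma~\ref{lem:tocolor}. This gives a coloring with $rd+1$ colors of a Schrijver graph whose chromatic number $\chi'$ satisfies $r(d+1)\le\chi'\le r(d+2)$. It spares at least $r-1$ colors, and
\[ r-1\ge r/2\ge r^{1-\varepsilon}(d+2)\ge(\chi')^{1-\varepsilon}.\]

For the second assertion, suppose that $\Lonely_N$ with $N=2^\ell+1$ has a reduction to $\Sch(n,k,m)$ with $n,t\le\ell^C$ for a constant $C$. Solving $\Lonely_N$ requires $\Omega(N)$ queries, because an adversary can keep matching each new query to an unused point. Running all the color trees and one output tree solves it with at most $t\cdot(n^{d+1}+1)$ queries. Hence $\chi\log n=\Omega(\ell)$, and in particular $\chi$ tends to infinity. Theorem~\ref{thm:limit} now gives $\chi-m=O(\chi\cdot\log\ell/\ell)$. Since $\chi\le\ell^C$, this is at most $\chi^{1-1/(2C)}$ for large $\ell$, which contradicts $\chi-m\ge\chi^{1-o(1)}$.
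\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The equivalence in Item~\ref{it:equiv} is given by Proposition~\ref{prop:amplify}. The $\PPAD$-hardness and Item~\ref{it:notin} follow from Theorem~\ref{thm:blocks} and Proposition~\ref{prop:blockshard}. Item~\ref{it:nothard} follows from Corollary~\ref{cor:threshold}, since $\chi-m\ge(1-\alpha)(\chi-1)$ for $\Sch_\alpha$.
\end{proof}

\end{document}
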